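\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{coro}{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}

\title{Data Remove the Phase Transition in\\ Two-Group Bayesian Structured Sparsity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Quantifying uncertainty about unknown groups requires sampling from a posterior that is far from log-concave. With two groups on a grid, the structured sparse prior is an Ising model, and under strong regularization its Gibbs sampler is exponentially slow in the side length. This paper shows that informative data from the model, however weak, remove this phase transition. In every dimension $d\ge3$ and at every regularization strength, including the critical one, the posterior influence of distant units decays exponentially. For $n$ units, the ordinary Gibbs sampler then converges from any start in $\exp\{(\log n)^{1-1/d+o(1)}\}$ sweeps, and the exponent cannot be improved. Exact posterior draws cost $n^{1+o(1)}$ updates.

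\medskip
\noindent\textbf{Key Words:} structured sparsity; heterogeneous effects; hidden Ising model; Gibbs sampler; exact sampling
\end{abstract}

\section{Introduction}

A researcher who expects effects to fall into groups, and who knows which units are neighbors, can express both beliefs by penalizing differences between neighboring effects. Goplerud (2021) turns this penalty into a prior, gives conditions for a proper posterior, and derives a Gibbs sampler. The aim is to find the groups and to report how sure one can be about them. Two obstacles remain. The prior is continuous, so no posterior draw contains an actual group. There is also no guarantee on how long the sampler must run.

The direct response to the first obstacle is to let each effect take only the group values. This makes the second obstacle much more serious. With two groups one obtains the hidden Ising model, the basic case of the models for which Geman and Geman (1984) introduced the Gibbs sampler. Its prior has a phase transition. Once the penalty passes a critical value, units influence each other at unlimited distances, and the sampler can be trapped in the wrong mode. Strong penalties are also the ones that pool the most information, so they matter most when the data on each unit are weak.

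This paper shows that the transition does not survive in the posterior. I assume that the units lie on a grid and that the data come from the model. I place no restriction on the penalty, the prior balance between the groups, or the noise level. Each unit's posterior probability of membership is then determined by nearby data, up to an exponentially small expected error. The joint posterior can be sampled exactly in almost linear time.

The argument rests on a comparison between experiments. For the purpose of screening out distant units, any informative likelihood does at least as well as a sufficiently weak likelihood of any other form. I can therefore replace the real data by whichever artificial data are easiest to analyze. At the critical penalty I reveal a few labels exactly, which pushes the model strictly below its critical point. Above it I observe a very sparse set of units, which suffices to select the correct mode.

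\section{Modelling Two Groups on a Grid}

The simulations in Goplerud (2021) give most units an effect of $1$ or $-1$, with membership unknown. I take these two values as the support of the effects and use a nearest-neighbor grid as the structure. Locations followed over time give a grid with $d=3$, and an experiment with $d$ ordered factors gives one of dimension $d$. To avoid edge effects, the grid is the torus $(\Z/N\Z)^d$, with $n=N^d$ units.

\begin{definition}\label{def:model}
Fix $d\ge3$, $\lambda>0$, $h\in\mathbb R$, and two distinct, strictly positive probability densities $f_+$ and $f_-$ on a common space. In the two-group model, $\beta\in\{-1,1\}^n$ has prior
\[
p(\beta)\propto\exp\Big(-\lambda\sum_{u\sim v}|\beta_u-\beta_v|+h\sum_v\beta_v\Big).
\]
Given $\beta$, the observations $y_v$ are independent with densities $f_{\beta_v}$.
\end{definition}

The leading example is $y_v\sim N(\beta_v,\sigma^2)$. Binary outcomes are covered as well. Since $|\beta_u-\beta_v|=1-\beta_u\beta_v$, the posterior is an Ising model with coupling $\lambda$ and data-dependent fields:
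\begin{equation}\label{eq:post}
p(x\mid y)\propto\exp\Big(\lambda\sum_{u\sim v}x_ux_v+\sum_vg_vx_v\Big),\qquad g_v=h+\frac12\log\frac{f_+(y_v)}{f_-(y_v)}.
\end{equation}
Let $\lambda_c$ denote the critical coupling of the Ising model on $\Z^d$.

The mode of Equation~\ref{eq:post} is a minimum cut (Greig, Porteous, and Seheult 1989). Sampling is harder. The algorithm of Jerrum and Sinclair (1993) needs all fields to have one sign. With mixed signs the general problem is equivalent to approximately counting independent sets in bipartite graphs (Goldberg and Jerrum 2007), for which Liu and Yin (2026) obtain running time $\exp\{\widetilde O(n^{1/3})\}$.

Faster methods are known under further conditions. One is $\lambda<\lambda_c$ (Ding, Song, and Sun 2023). Another is that the fields are strong and independent (Helmuth et al.\ 2021). El Alaoui et al.\ (2023) and Han (2026) obtain polynomial-time samplers for independent fields by \emph{assuming} that the influence of distant units decays exponentially. For independent centered Gaussian fields, that decay always holds in the plane (Ding and Xia 2021; Aizenman, Harel, and Peled 2020). It is false when $d\ge3$, $\lambda>\lambda_c$, and the fields are weak (Ding, Liu, and Xia 2024). A proof for Equation~\ref{eq:post} must therefore use the fact that the fields carry information about a draw from the prior.

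\section{Bayesian Inference for the Groups}

Throughout, $c$ and $C$ are positive constants that may change from line to line. They depend on $d,\lambda,h,f_\pm$ but not on $N$. Probabilities over the data refer to Definition~\ref{def:model}. The proofs are in the two appendices.

\subsection{Theoretical Analysis of the Posterior}

Let $B_r(v)$ be the cube of units within $\ell_\infty$ distance $r$ of $v$. Compute the posterior probability that $x_v=1$ twice, first setting every unit outside the cube to $1$ and then setting them all to $-1$. Call the difference $\Delta_v(r)$. Both calculations use only the data in the cube, and the true posterior probability lies between them.

\begin{theorem}\label{thm:decay}
In every model specified by Definition~\ref{def:model},
\[
\E\,\Delta_v(r)\le Ce^{-cr}\qquad\text{for all units $v$ and all }1\le r\le N/10.
\]
\end{theorem}

Without data, this bound fails for $h=0$ and every $\lambda\ge\lambda_c$. Rebeschini and van Handel (2015) use monotonicity to pass qualitative mixing properties from a prior to its posterior. Theorem~\ref{thm:decay} gives the posterior a property that the prior lacks.

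\subsection{Sampling from the Posterior}

The Gibbs sampler redraws each unit from its full conditional at the rings of a rate-one Poisson clock. I call one unit of time a sweep. Using the same clocks and uniform variables for all starting values preserves their coordinatewise order. Hence all chains have met once the chains $X^+$ and $X^-$, started from all $1$ and all $-1$, have met. Define
\[
T_n=\exp\big\{(\log n)^{1-1/d}(\log\log n)^{36d^2}\big\}=n^{o(1)}.
\]

\begin{theorem}\label{thm:mix}
Fix $K>0$. For all large $n$, with probability at least $1-n^{-K}$ over the data, the Gibbs sampler satisfies
\[
\Pr\big(X^+_{T_n}\ne X^-_{T_n}\big)\le1/n.
\]
This holds simultaneously for the posterior and for every Ising model on the torus whose couplings and fields are each within $(\log n)^{-3d-3}$ of those in Equation~\ref{eq:post}.
\end{theorem}

The last sentence permits plugging in estimates of the hyperparameters, even from the same data, if they are that accurate. Applying the theorem to successive time intervals gives the following.

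\begin{coro}
For the same data sets, the sampler is within $n^{-j}$ of the posterior in total variation after $jT_n$ sweeps, for every integer $j\ge1$ and every start. Coupling from the past (Propp and Wilson 1996) returns an exact posterior draw after $O(nT_n)=n^{1+o(1)}$ updates in expectation.
\end{coro}

Coupling from the past is exact for every data set. The model is needed only to bound its running time. The next result shows that the exponent $1-1/d$ is correct.

\begin{theorem}\label{thm:lower}
Let $h=0$, $\lambda>\lambda_c$, and $y_v\sim N(\beta_v,\sigma^2)$. With probability tending to one, the Gibbs sampler from its worst start needs at least $\exp\{c(\log n/\log\log n)^{1-1/d}\}$ sweeps to come within $1/4$ of the posterior in total variation.
\end{theorem}

The cause is a small region where the evidence happens to be balanced. This mechanism is familiar for disordered magnets (Cesi, Maes, and Martinelli 1997; El Alaoui et al.\ 2023).

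\section{Conclusion}

For two groups on a grid, one can have exact groups, strong pooling, and exact Bayesian uncertainty at an almost linear cost in the number of units. The results are asymptotic, and their constants depend on the noise level. They do not cover arbitrary data or arbitrary graphs. I also leave open the case of three or more groups, because the proof uses inequalities that are specific to the Ising model.

\section*{References}
{\small
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=0pt\parsep=1pt}
\item Aizenman, M., and G. Grimmett. 1991. Strict monotonicity for critical points in percolation and ferromagnetic models. \emph{J. Stat. Phys.} 63.
\item Aizenman, M., M. Harel, and R. Peled. 2020. Exponential decay of correlations in the 2D random field Ising model. \emph{J. Stat. Phys.} 180.
\item Berger, N., C. Kenyon, E. Mossel, and Y. Peres. 2005. Glauber dynamics on trees and hyperbolic graphs. \emph{Probab. Theory Relat. Fields} 131.
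\item Bodineau, T. 2005. Slab percolation for the Ising model. \emph{Probab. Theory Relat. Fields} 132.
\item Cesi, F., C. Maes, and F. Martinelli. 1997. Relaxation of disordered magnets in the Griffiths' regime. \emph{Commun. Math. Phys.} 188.
\item Ding, J., Y. Liu, and A. Xia. 2024. Long range order for three-dimensional random field Ising model throughout the entire low temperature regime. \emph{Invent. Math.} 238.
\item Ding, J., J. Song, and R. Sun. 2023. A new correlation inequality for Ising models with external fields. \emph{Probab. Theory Relat. Fields} 186.
\item Ding, J., and J. Xia. 2021. Exponential decay of correlations in the two-dimensional random field Ising model. \emph{Invent. Math.} 224.
\item Duminil-Copin, H., S. Goswami, and A. Raoufi. 2020. Exponential decay of truncated correlations for the Ising model in any dimension for all but the critical temperature. \emph{Commun. Math. Phys.} 374.
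\item Duminil-Copin, H., A. Raoufi, and V. Tassion. 2019. Sharp phase transition for random-cluster and Potts models via decision trees. \emph{Ann. Math.} 189.
\item El Alaoui, A., R. Eldan, R. Gheissari, and A. Piana. 2023. Fast relaxation of the random field Ising dynamics. arXiv:2311.06171.
\item Geman, S., and D. Geman. 1984. Stochastic relaxation, Gibbs distributions, and the Bayesian restoration of images. \emph{IEEE Trans. Pattern Anal. Mach. Intell.} 6.
\item Goldberg, L. A., and M. Jerrum. 2007. The complexity of ferromagnetic Ising with local fields. \emph{Combin. Probab. Comput.} 16.
\item Goplerud, M. 2021. Modelling heterogeneity using Bayesian structured sparsity. arXiv:2103.15919.
\item Greig, D., B. Porteous, and A. Seheult. 1989. Exact maximum a posteriori estimation for binary images. \emph{J. R. Stat. Soc. B} 51.
\item Grimmett, G. 2006. \emph{The Random-Cluster Model}. Springer.
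\item Han, Y. 2026. Glauber dynamics for random field Ising models on bounded degree graphs and MLSI. arXiv:2605.02002.
\item Helmuth, T., H. Lee, W. Perkins, M. Ravichandran, and Q. Wu. 2021. Approximation algorithms for the random-field Ising model. arXiv:2108.11889.
\item Jerrum, M., and A. Sinclair. 1993. Polynomial-time approximation algorithms for the Ising model. \emph{SIAM J. Comput.} 22.
\item Liu, J., and Y. Yin. 2026. Approximating \#BIS in $\exp(\widetilde O(n^{1/3}))$ time. arXiv:2611.06657.
\item Martinelli, F., and E. Olivieri. 1994. Approach to equilibrium of Glauber dynamics in the one phase region I. \emph{Commun. Math. Phys.} 161.
\item Ott, S. 2020. Weak mixing and analyticity of the pressure in the Ising model. \emph{Commun. Math. Phys.} 377.
\item Pisztora, A. 1996. Surface order large deviations for Ising, Potts and percolation models. \emph{Probab. Theory Relat. Fields} 104.
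\item Propp, J., and D. Wilson. 1996. Exact sampling with coupled Markov chains and applications to statistical mechanics. \emph{Random Struct. Algorithms} 9.
\item Rebeschini, P., and R. van Handel. 2015. Phase transitions in nonlinear filtering. \emph{Electron. J. Probab.} 20.
\end{list}}

\appendix
\numberwithin{equation}{section}

\section{Proof of the Decay of Influence}

I call units sites and their values spins. Distances are in $\ell_\infty$, and $\partial G$ is the exterior nearest-neighbor boundary of $G$. Write $\Delta(v,\Lambda)$ for the analogue of $\Delta_v(r)$ with a general region $\Lambda$ in place of $B_r(v)$. The proofs draw on six known facts.

\begin{enumerate}[label=R\arabic*]
\item With nonnegative couplings and arbitrary fields or pinned sites, the Ising measure increases stochastically with its boundary condition. Hence $\Delta(v,\Lambda)$ decreases as $\Lambda$ grows. If $v\in G$ and $G\cup\partial G\subseteq\Lambda$, a monotone coupling of the spins on $\partial G$ gives
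\begin{equation}\label{eq:screen}
\Delta(v,\Lambda)\le\Delta(v,G)\sum_{u\in\partial G}\Delta(u,\Lambda).
\end{equation}

\item Without data, $\Delta_v(r)\le Ce^{-cr}$ if $h\ne0$ (Ott 2020), or if $h=0$ and $\lambda<\lambda_c$ (Duminil-Copin, Raoufi, and Tassion 2019).

\item Let $\langle\cdot\rangle_g$ denote expectation in a finite Ising model with nonnegative couplings and field vector $g$. For any $g$ and any $g'\ge0$,
\[
\langle x_v\rangle_{g+g'}-\langle x_v\rangle_{g-g'}\le2\langle x_v\rangle_{g'}
\]
(Ding, Song, and Sun 2023).

\item Let $h=0$ and $p=1-e^{-2\lambda}$. Open each edge with equal endpoint spins independently with probability $p$. The open edges $\omega$ follow the random-cluster (FK) measure. Given $\omega$, clusters without pinned sites carry independent fair spins. Given the edges outside a set, the edges inside follow an FK measure whose boundary condition records the outside connections. Each edge is closed with conditional probability at least $1-p$. For $\lambda>\lambda_c$, the states $\mu^\pm$ on $\Z^d$ arise from the infinite-volume FK measure $\phi$ by giving the infinite cluster spin $\pm1$, and $m_*=\phi(0\leftrightarrow\infty)>0$ (Grimmett 2006).

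\item Let $h=0$, $\lambda>\lambda_c$, and let $\rho$ be large.
\begin{enumerate}
\item Any two FK measures on $B_{2\rho}(u)$, restricted to the edges of $B_\rho(u)$, are within $e^{-c\rho}$ in total variation (Duminil-Copin, Goswami, and Raoufi 2020).
\item Call $B_\rho(u)$ \emph{regular} if $\omega$, restricted to it, has a cluster that meets all its faces and contains every open path in it of diameter at least $\rho/2$. This has probability at least $1-e^{-c\rho}$ under every FK measure on $B_{2\rho}(u)$ (Pisztora 1996; Bodineau 2005).
\item In a cube of side $\rho$ with free boundary, $\Pr(|\sum_vx_v|\le1)\le\exp(-c\rho^{d-1})$ (Pisztora 1996; Bodineau 2005).
\end{enumerate}
Let $e_u$ indicate that $u$ has an open path to distance $\rho$. Applying (b) to all radii from $\rho$ upward, and then (a), gives
\begin{equation}\label{eq:arm}
\phi(e_u=1,\ u\not\leftrightarrow\infty)\le Ce^{-c\rho},\qquad|\psi(e_u=1)-m_*|\le Ce^{-c\rho}
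\end{equation}
for every FK measure $\psi$ on $B_{2\rho}(u)$.

\item A graph of maximum degree $D$ has at most $(eD)^q$ connected sets of size $q$ through a given vertex. Now take a connected set of at least $q(21w)^d$ sites containing $v$. Starting from $v$, one can greedily select $q$ of its sites, each at distance exactly $10w+1$ from the set already selected. Call the result a \emph{$w$-skeleton}. At most $(e(23w)^d)^q$ such skeletons start from $v$.
\end{enumerate}

The main work is the following bound, from which Theorems~\ref{thm:decay} and~\ref{thm:mix} are deduced. Put $\alpha=1/(9d)$.

\begin{proposition}\label{prop:main}
There is an $r_0$ such that, if $r_0\le r\le N/10$ and $v_1,\dots,v_q$ are pairwise more than $10r$ apart, then $\E\prod_{i=1}^q\Delta_{v_i}(r)\le\exp(-qr^\alpha)$.
\end{proposition}

\subsection{Comparing Experiments}

Let $\beta$ follow the prior on $B_r(0)$ with an arbitrary boundary condition $\xi$. Allow each site its own likelihood. Let $m^\pm$ be the posterior means of $x_0$ computed with boundary condition $\pm1$, so that $\Delta_0(r)=(m^+-m^-)/2$. Define
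\[
\epsilon_0=(1+e^{4d\lambda+2|h|})^{-1},\qquad\kappa_0=\epsilon_0(1-\epsilon_0)\|f_+-f_-\|_1^2\in(0,1),\qquad\tau=\sqrt{\kappa_0}/2.
\]

\begin{lemma}\label{lem:compare}
Replace the observation at each site $j$ by any one of the following:
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item no observation;
\item $\beta_j$ itself with probability $\kappa_0$, and nothing otherwise;
\item a sign $y_j\in\{-1,1\}$ with conditional mean $\tau\beta_j$.
\end{enumerate}
Then $\E m^+$ does not decrease and $\E m^-$ does not increase.
\end{lemma}

Case (i) is in substance the monotonicity used by Rebeschini and van Handel (2015) and El Alaoui et al.\ (2023). Trading one local modification for another is in the spirit of Aizenman and Grimmett (1991).

\medskip\noindent\emph{Proof.} Change one site $j$ at a time, and condition on the observations at all other sites. Let $a$ and $b$ be the resulting probabilities that $x_j=1$ under the boundary conditions $+1$ and $\xi$. Then $a\ge b$ by R1, and $\epsilon_0\le a\le1-\epsilon_0$.

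An observation at $j$ with densities $\tilde f_\pm$ changes $a$ to $a'=a\tilde f_+/\tilde f_a$, where $\tilde f_a=a\tilde f_++(1-a)\tilde f_-$. By R1, $m^+$ is a nondecreasing affine function of $a'$. The coefficients of this function do not involve $\tilde f_\pm$. The observation has true density $\tilde f_b$, and $\int a'\tilde f_a=a$. Therefore
\[
\E a'=a-(a-b)\kappa,\qquad\kappa=a(1-a)\int\frac{(\tilde f_+-\tilde f_-)^2}{\tilde f_a}.
\]
For the original densities, Cauchy--Schwarz gives $\kappa\ge\kappa_0$. For the three replacements, $\kappa$ equals $0$, $\kappa_0$, and $4a(1-a)\tau^2/(1-\tau^2(2a-1)^2)\le\tau^2$. Each is at most $\kappa_0$, so $\E m^+$ cannot decrease. For $m^-$ the same formula applies with $a\le b$. \hfill$\square$

\medskip
If $h\ne0$, replacement (i) and R2 give $\E\Delta_0(r)\le Ce^{-cr}$ uniformly in $\xi$. Given $\beta$ outside the cubes $B_r(v_i)$, the variables $\Delta_{v_i}(r)$ are independent. This proves Proposition~\ref{prop:main} for $h\ne0$. The next two subsections assume $h=0$.

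\subsection{Regularization up to the Critical Value}

Let $\lambda\le\lambda_c$. Use replacement (ii) at the odd sites of $B_r(0)$, meaning those with odd coordinate sum, and (i) elsewhere. Revealing a site deletes it from the graph and adds a field at its neighbors. The boundary conditions $\pm1$ contribute further fields $\pm g'$ with $g'\ge0$. By R3, $\Delta_0(r)$ is at most the mean of $x_0$ in the zero-field model with plus boundary in which every coupling at a revealed site is set to zero.

I next show that this random deletion does at least as much as a fixed reduction in $\lambda$. Fix an odd site $j$, and give all edges not touching $j$ arbitrary couplings in $[0,\lambda]$. Let $F(u)$ be the mean of $x_0$ when the $2d$ edges at $j$ have coupling $\tanh^{-1}u$, for $0\le u\le u_0=\tanh\lambda$. Griffiths' inequality says that $F$ is nondecreasing. Taking expectations at $u=0$, we have $F(u)-F(0)=P(u)/Q(u)$, where
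\[
P(u)=\Big\langle(x_0-F(0))\prod_{i\sim j}(1+ux_ix_j)\Big\rangle,\qquad Q(u)=\Big\langle\prod_{i\sim j}(1+ux_ix_j)\Big\rangle.
\]
Both are polynomials of degree at most $2d$. On $[0,u_0]$ we have $(1-u_0)^{2d}\le Q\le4^d$, and hence $|P|\le4^d(F(u_0)-F(0))$. Markov's inequality for polynomials bounds $|P'|$ and $|Q'|$ by $8d^2/u_0$ times these upper bounds. Thus $F'\le C(F(u_0)-F(0))$ on $[0,u_0]$. It follows that some $\lambda'\in(0,\lambda)$, depending only on $d,\lambda,\kappa_0$, satisfies
\[
(1-\kappa_0)F(u_0)+\kappa_0F(0)\le F(\tanh\lambda').
\]

Apply this at each odd site in turn. Every edge touching $B_{r-1}(0)$ then has coupling $\lambda'$, since it has exactly one odd endpoint. By R1, $\E\Delta_0(r)$ is at most the mean of $x_0$ on $B_{r-1}(0)$ with plus boundary and coupling $\lambda'<\lambda_c$. By R2 this is at most $Ce^{-cr}$. The bound is uniform in $\xi$, so Proposition~\ref{prop:main} follows as before.

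\subsection{Regularization above the Critical Value}

\begin{lemma}\label{lem:low}
Let $\lambda>\lambda_c$, and draw $\beta$ from $\mu^+$ or from $\mu^-$. Then $\E\Delta_0(r)\le C\exp(-cr^{1/(8d)})$.
\end{lemma}

\noindent\emph{Proof.} By symmetry take $\beta\sim\mu^+$, and let $r$ be large. Lemma~\ref{lem:compare} applies after conditioning on $\beta$ outside $B_r(0)$. Replacement (i), R4, and Equation~\ref{eq:arm} give $\E m^+\le m_*+Ce^{-cr}$. It remains to bound $\E m^-$ from below.

\paragraph{Step 1: A sparse experiment.} Set
\[
k=\lfloor r^{1/(8d)}\rfloor,\qquad\rho=k^2,\qquad\ell=100k^3,\qquad M=\ell^d.
\]
For $z\in\Z^d$ with $|z|_\infty\le M^2$, \emph{cell} $z$ is the cube $B_\ell((2\ell+1)z)$. The cells lie in $B_{r/2}(0)$, and their number is polynomial in $k$. Two cells are adjacent if their indices are at $\ell_\infty$ distance one.

In each cell, use replacement (iii) at the $k$ sites displaced from the center by $11\rho,22\rho,\dots,11k\rho$ along the first axis. Use (i) at all other sites. For an observed site $j$ write $\tau_j=\tau y_j$, so $|\tau_j|\le1/2$. Products over $j\in z$ run over the observed sites in cell $z$. Define $L_z^\pm=\prod_{j\in z}(1\pm\tau_jm_*)$.

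By R4 and Equation~\ref{eq:arm}, the $k$ observed spins in a cell are within $Cke^{-c\rho}$ in total variation of independent signs with mean $m_*$. For such signs, $\log(L_z^+/L_z^-)$ is a sum of $k$ independent bounded terms with a common mean $2\gamma>0$. Hoeffding's inequality and a union bound show that, with probability at least $1-e^{-ck}$,
\begin{equation}\label{eq:favor}
L_z^-\le e^{-\gamma k}L_z^+\qquad\text{for every cell }z.
\end{equation}
Fix data satisfying Equation~\ref{eq:favor}. It suffices to prove that $m^-\ge m_*-Ce^{-ck}$.

Let $\nu$ be the joint law of $(x,\omega)$ under the prior on $B_r(0)$ with minus boundary. The posterior reweights $\nu$ by $\prod_j(1+\tau_jx_j)$. Among the origin and the observed sites, any site with $e_j=0$ is alone in its cluster and has a fair spin. Averaging over these spins gives
\[
m^-=\tilde\nu(e_0x_0),\qquad\text{where}\quad\tilde\nu\propto\nu\prod_zW_z,\quad W_z=\prod_{j\in z}(1+\tau_je_jx_j)\in[2^{-k},2^k].
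\]

Call a cell regular if $B_\rho(u)$ is regular for every $u$ within distance one of the cell. The crossing clusters of two regular cubes with neighboring centers are connected, because each crosses their intersection. A regular cell therefore has a \emph{main cluster}, which contains every site of the cell that has an open path to distance $\rho/2$. Adjacent regular cells share their main cluster. A regular cell has \emph{type} $+$ or $-$ according to the spin of that cluster, and an irregular cell has type $0$. In a cell of type $\pm$,
\[
W_z=F_z^\pm(\omega):=\prod_{j\in z}(1\pm\tau_je_j).
\]

\paragraph{Step 2: Conditioning.} Let $U$ be a set of edges inside the cells, and let $\omega^U$ be $\omega$ with the edges of $U$ closed. A cluster of $\omega^U$ is \emph{large} if its diameter is at least $\rho$. Let $\mathcal G_U$ record $\omega^U$ and the spins of its large clusters. Let $\psi$ be the FK measure on $U$ with the boundary condition from $\omega^U$ and with all large clusters wired together.

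Summing over the unrecorded spins shows that, under $\nu$ given $\mathcal G_U$, the edges in $U$ have law $\psi(\cdot\mid\mathcal D)$. Here $\mathcal D$ is the event that no two large clusters of opposite spin are joined. Clusters of $\omega$ that meet $U$ and contain no large cluster have independent fair spins.

\paragraph{Step 3: Locating a region of the wrong type.} Suppose cell $0$ is not of type $+$. Let $A^{(s)}$ be its connected component among the cells with $|z|_\infty\le s$ that are not of type $+$. Since $(1+1/M)^{M^2}>(2M^2+1)^d$, some $s<M^2$ satisfies $|A^{(s+1)}|\le(1+1/M)|A^{(s)}|$. Put $A=A^{(s)}$, and let $A'$ be the set of cells outside $A$ and adjacent to it. Any cell of $A'$ not of type $+$ belongs to $A^{(s+1)}\setminus A^{(s)}$.

Hence there are a connected set $A\ni0$, a partition $A=A_-\cup A_0$, and a set $J\subseteq A'$ with $|J|\le|A|/M$ for which the following event occurs:
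\[
\mathcal E=\{\text{the cells of $A_-$, $A_0$, and $A'\setminus J$ have types $-$, $0$, and $+$, respectively}\}.
\]
Types $+$ and $-$ are never adjacent, so
\begin{equation}\label{eq:layer}
|A'|\le3^d|A_0|+|J|.
\end{equation}
By R6, there are at most $C^q$ choices of $(A_-,A_0,J)$ with $|A|=q$.

\paragraph{Step 4: The probability of such a region.} Fix one choice. Let $U$ consist of the edges with both endpoints in the cells of $A\cup A'$. Condition on a value of $\mathcal G_U$ compatible with $\mathcal E$. This determines $W_z$ for every $z\notin A\cup A'$. With $W=\prod_{z\in A\cup A'}W_z$,
\begin{equation}\label{eq:ratio}
\tilde\nu(\mathcal E\mid\mathcal G_U)=\frac{\psi(\mathcal D)\,\nu(\one_{\mathcal E}W\mid\mathcal G_U)}{\psi(\mathcal D)\,\nu(W\mid\mathcal G_U)}.
\end{equation}

A large cluster can meet $U$ only on the boundary of the region formed by these cells. If it does so in a cell of type $+$, it is part of the main cluster and has spin $+1$. Let $\Gamma$ be the set of edges of $U$ touching a large cluster of spin $-1$. All such contacts occur in cells of $J$, so $|\Gamma|\le C\ell^d|J|\le C|A|$. Closing $\Gamma$ ensures $\mathcal D$. Put $\psi'=\psi(\cdot\mid\Gamma\text{ is closed})$.

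The edges of $\Gamma$ and the wired sites are at distance at least $\ell$ from the cells of $A$. So R5 gives two estimates for $z\in A$, valid under both $\psi$ and $\psi'$:
\begin{enumerate}[label=(\Roman*),itemsep=0pt]
\item For $j\in z$, the mean of $e_j$ given the edges outside $B_{2\rho}(j)$ is $m_*+O(e^{-c\rho})$.
\item Given the edges outside the $(2\rho+1)$-neighborhood of cell $z$, that cell is irregular with probability at most $e^{-c\rho}$.
\end{enumerate}

For the numerator of Equation~\ref{eq:ratio}, choose at least $|A_0|/2^d$ pairwise nonadjacent cells of $A_0$. Their neighborhoods in (II), and the cubes in (I) for observed sites in $A_-$, are all disjoint. We may thus apply the estimates one after another. There are only polynomially many sites, so the errors in (I) cost at most a factor of two in total. The numerator is at most
\begin{equation}\label{eq:num}
2\cdot2^{k(|A_0|+|A'|)}\,e^{-c\rho|A_0|}\prod_{z\in A_-}L_z^-.
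\end{equation}

For the denominator, let $F^+=\prod_{z\in A}F_z^+$. By (I), $\psi'(F^+)\ge\frac12\prod_{z\in A}L_z^+$. By (II) and $2^{-k}\le F_z^+\le2^k$, each $z\in A$ satisfies
\[
\psi'\big(F^+\one\{z\text{ is irregular}\}\big)\le4^ke^{-c\rho}\,\psi'(F^+).
\]
Since $\rho=k^2$, configurations in which all cells of $A$ are regular contribute at least half of $\psi'(F^+)$. In such a configuration these cells share one main cluster. It contains no large cluster of spin $-1$, because $\Gamma$ is closed. Its spin is therefore $+1$ with probability at least $1/2$. By R4, the denominator is at least
\begin{equation}\label{eq:den}
\tfrac18(1-p)^{|\Gamma|}\,2^{-k|A'|}\prod_{z\in A}L_z^+.
\end{equation}

Divide Equation~\ref{eq:num} by Equation~\ref{eq:den}. Use Equation~\ref{eq:favor} on $A_-$ and $L_z^+\ge2^{-k}$ on $A_0$. This gives
\[
\tilde\nu(\mathcal E)\le C^{|A|}\,4^{k(|A_0|+|A'|)}\,e^{-c\rho|A_0|-\gamma k|A_-|}\le(Ce^{-\gamma k})^{|A|},
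\]
where the last step uses Equation~\ref{eq:layer}, $\rho=k^2$, and $k|J|\le|A|$. Summing over the choices in Step 3,
\begin{equation}\label{eq:plus}
\tilde\nu(\text{cell $0$ is not of type }+)\le Ce^{-\gamma k}.
\end{equation}

\paragraph{Step 5: The spin at the origin.} Now let $U$ be the edges of $B_{2\rho}(0)$. Every $W_z$ is determined by $\mathcal G_U$, so $\tilde\nu$ and $\nu$ agree given $\mathcal G_U$. Consider the $\mathcal G_U$-measurable event that no large cluster of spin $-1$ meets $U$. It holds whenever cell $0$ has type $+$. On this event the conditional law of the edges in $U$ is $\psi$, and Equation~\ref{eq:arm} applies. Together with Equation~\ref{eq:plus}, this gives $\tilde\nu(e_0)\ge m_*-Ce^{-ck}$. Finally, $e_0x_0=e_0$ when cell $0$ has type $+$. Hence $m^-\ge m_*-Ce^{-ck}$. \hfill$\square$

\medskip
To finish Proposition~\ref{prop:main}, I transfer Lemma~\ref{lem:low} to the torus. Generate $\beta$ from $\omega$ as in R4. Let $D_i^\pm(\omega)$ be the expectation of $\Delta_{v_i}(r)$ when the sites joined to the faces of $B_{2r}(v_i)$ receive spin $\pm1$ and the other clusters in that cube receive fair spins. Put
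\[
D_i=\one\{B_{2r}(v_i)\text{ is irregular}\}+D_i^++D_i^-.
\]
This depends only on the edges of $B_{2r}(v_i)$.

Condition on $\omega$ and on the spins of all clusters not contained in the interior of one of these cubes. The $\Delta_{v_i}(r)$ are then independent. If $B_{2r}(v_i)$ is regular, the sites of $B_r(v_i)$ joined to its faces lie in one cluster. So the conditional mean of $\Delta_{v_i}(r)$ is at most $D_i$.

Lemma~\ref{lem:low}, R5(b), and Equation~\ref{eq:arm} give $\phi(D_i)\le C\exp(-cr^{1/(8d)})$. By R5(a), a bound of the same form holds on the torus given the edges outside $B_{4r}(v_i)$. These larger cubes are disjoint. Thus $\E\prod_iD_i\le\exp(-qr^\alpha)$ for large $r$, which completes the proof of Proposition~\ref{prop:main}. \hfill$\square$

\subsection{Proof of Theorem 1}

I use the disagreement representation of Aizenman, Harel, and Peled (2020). Add a variable $x_e\in\{-1,0,1\}$ at the midpoint of each edge. Give each incident pair $(u,e)$ the weight $\sqrt p$, $\sqrt{1-p}$, or $0$ according as $x_e$ equals $x_u$, $0$, or $-x_u$. Keep the fields $g_u$. Summing over midpoints recovers the posterior. These weights are log-supermodular, so the extended model also increases with its boundary condition.

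Take independent draws $X$ and $X'$ on $B_r(v)$ with plus and minus boundary. Consider the connected set of sites and midpoints through $v$ on which they differ. The sign of $X-X'$ is constant on this set, since $X_u>X'_u$ forces $X_e\ge0\ge X'_e$ on incident edges. If the set contains no site outside the cube, exchanging $X$ and $X'$ on it preserves the weight and reverses that sign. Therefore
\[
\Delta_v(r)=\Pr\big(v\text{ is joined to a site outside }B_r(v)\text{ by a path on which }X>X'\big).
\]

Fix $w\ge r_0$ with $e(23w)^d\exp(-w^\alpha)\le e^{-1}$, and let $r$ be large. By R6, the initial part of such a path, inside $B_{r-w}(v)$, contains a $w$-skeleton $u_1,\dots,u_q$ with $q=\lfloor(r-w)/(21w)^d\rfloor$. Each $u_i$ is joined to a site outside $B_w(u_i)$ by a path on which $X>X'$. These events increase in $X$ and decrease in $X'$. Given both draws at the sites outside the cubes $B_w(u_i)$, they are independent, and the $i$th has probability at most $\Delta_{u_i}(w)$. Summing over skeletons and applying Proposition~\ref{prop:main},
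\[
\E\Delta_v(r)\le\big(e(23w)^d\exp(-w^\alpha)\big)^q\le e^{-q}.
\]
Small values of $r$ are absorbed into $C$. \hfill$\square$

\section{Proofs for the Gibbs Sampler}

\subsection{Proof of Theorem 2}

The first ingredient is the usual canonical path bound (Berger et al.\ 2005), stated so that it is uniform in the fields.

\begin{lemma}\label{lem:small}
Consider at most $V$ sites of $\Z^d$, with couplings in $[0,2\lambda]$ and arbitrary fields. From any start, the Gibbs sampler is within $e^{-V}$ of equilibrium in total variation at time $t_0=\exp(CV^{1-1/d})$.
\end{lemma}

\noindent\emph{Proof.} Tile $\Z^d$ by cubes of side $s=\lceil V^{1/d}\rceil$, shifted so that at most $dV/s$ edges of the set join different cubes. Order the sites cube by cube, and lexicographically within each cube. Every initial segment then has at most $dV/s+ds^{d-1}\le CV^{1-1/d}$ edges to the remaining sites.

Draw $x$ and $x'$ independently from equilibrium, and turn $x$ into $x'$ one site at a time in this order. Consider the pair of states before and after site $i$ is changed. Deleting the edges between the earlier sites, site $i$, and the later sites changes all probabilities by at most a factor $\exp(CV^{1-1/d})$. After this deletion, the pair has the law of an equilibrium state and its Gibbs update at $i$. By Cauchy--Schwarz, the variance of any function is thus at most $V\exp(CV^{1-1/d})$ times its Dirichlet form. This bounds the inverse spectral gap.

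By time $3V$, every site has been updated except with probability $Ve^{-3V}$. Each update has probabilities within a constant factor of those given by its field alone. Once all sites are updated, the law of the chain given the update times therefore has density at most $e^{CV}$ relative to equilibrium. The gap bound completes the proof. \hfill$\square$

\paragraph{The event on the data.} Let $w=\lceil(\log\log n)^{18d}\rceil$ and $\eta=\exp(-w^\alpha/2)$, so that $\eta\le\exp\{-(\log\log n)^2/2\}$. Call a site $u$ \emph{slow} if $\Delta_u(w)>\eta$. Put $q=\lceil\log n\rceil$. By Proposition~\ref{prop:main} and Markov's inequality, a given $w$-skeleton of size $q$ is entirely slow with probability at most $\eta^q$. By R6, every connected set of slow sites has fewer than $q(21w)^d$ members, except with probability
\[
n\big(e(23w)^d\eta\big)^q\le n^{-K}.
\]
Fix data with this property.

Let $G_v$ consist of $v$ and the components of slow sites that contain or neighbor it. No site of $\partial G_v$ is slow. Let $\Lambda_v$ be the set of sites within distance $w+1$ of $G_v$. It is connected and has at most $V=\lceil Cw^{2d}\log n\rceil$ sites, so it lies in $B_V(v)$. By R1, $\Delta(v,\Lambda_v)\le2dV\eta$.

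Perturbing the couplings and fields as in the theorem changes $\Delta(v,\Lambda_v)$ by at most $CV(\log n)^{-3d-3}$. From now on, work in any one such model, and put $\epsilon=(\log n)^{-3d-1}$. For large $n$ and all $v$,
\[
\Delta_v(V)\le\Delta(v,\Lambda_v)\le\epsilon.
\]
Let $j=\lceil3\log_2n\rceil$ and $L=j(V+1)\le(\log n)^3$. Apply Equation~\ref{eq:screen} to successive cubes of radii $0,V+1,\dots,L$. Each step gains a factor of at most $(2L+3)^d\epsilon\le1/4$. Hence $\Delta_v(L)\le n^{-3}$ for all $v$.

\paragraph{Coalescence.} Define $D(t)=\max_v\Pr(X_t^+(v)\ne X_t^-(v))$. The two chains lie between the chains on $\Lambda_v$ with frozen plus and minus boundary. Lemma~\ref{lem:small} gives $D(t_0)\le\epsilon+2e^{-V}\le2\epsilon$.

The rest follows the recursion of Martinelli and Olivieri (1994):
\begin{equation}\label{eq:MO}
D(t+s)\le(2L+1)^dD(t)D(s)+n^{-3}.
\end{equation}
To verify it, fix $v$ and let $B=B_L(v)$. The chains differ somewhere in $B$ at time $t$ with probability at most $|B|D(t)$. Whatever their states at that time, they differ at $v$ at time $t+s$ with conditional probability at most $D(s)$. This accounts for the first term.

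For the second, let $X$ be a stationary chain using the same updates. Let $Y^\pm$ be the chains on $B$ with frozen boundary $\pm1$, both started at time $t$ from $X_t$. If $X_t^+$ and $X_t^-$ agree on $B$, then $Y^-\le X^-\le X^+\le Y^+$ on $B$ from then on. By R1, the initial law of $Y^+$ is stochastically below its equilibrium, and it stays so. Likewise, $Y^-$ stays above its own equilibrium. Thus $\Pr(Y^+(v)\ne Y^-(v))\le\Delta_v(L)$ at all later times, which proves Equation~\ref{eq:MO}.

Taking $s=t_0$ gives $D(t+t_0)\le D(t)/2+n^{-3}$, and so $D(jt_0)\le3n^{-3}$. A union bound over sites shows that the chains have met by time $jt_0$ except with probability $3n^{-2}$. Finally, $V^{1-1/d}\le C(\log n)^{1-1/d}(\log\log n)^{36d(d-1)}$, so $jt_0\le T_n$ for large $n$. \hfill$\square$

\subsection{Proof of Theorem 3}

Here $g_v=y_v/\sigma^2$. Let $Q$ be a cube of odd side $R$, and let $n_v$ count the neighbors of $v\in Q$ outside $Q$. For a constant $H$ chosen below, call $Q$ \emph{balanced} if
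\[
|g_v+\lambda n_v|\le R^{-2}\quad(v\in Q),\qquad g_u\ge H\quad(u\in\partial Q).
\]
Given $\beta$, this has probability at least $\exp(-CR^d\log R)$. Take the largest odd $R$ for which this bound is at least $n^{-1/2}$. Then $R\ge c(\log n/\log\log n)^{1/d}$. There are $\lfloor N/(R+2)\rfloor^d$ cubes whose events are independent given $\beta$. So some cube is balanced with probability tending to one.

For a balanced $Q$, the posterior marginal of $x_Q$ is proportional to the zero-field Ising measure on $Q$ with free boundary, multiplied by
\[
\exp\Big(\sum_{v\in Q}(g_v+\lambda n_v)x_v\Big)\;\E_{\mathrm{out}}\exp\Big(-2\lambda\sum_{u\in\partial Q}x_{v(u)}\one\{x_u=-1\}\Big).
\]
Here $v(u)$ is the neighbor of $u$ in $Q$, and $\E_{\mathrm{out}}$ refers to the posterior with $Q$ deleted. Under that measure, each $u\in\partial Q$ has spin $-1$ with probability at most $\delta=e^{4d\lambda-2H}$, given all other spins. The expectation therefore lies between $(1-\delta)^{|\partial Q|}$ and $(1+\delta e^{2\lambda})^{|\partial Q|}$.

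Let $c_1$ be the constant in R5(c), and put $b=c_1R^{d-1}/4$. If $H$ is a large enough constant and $R$ is large, the marginal of $x_Q$ is within a factor $e^b$ of the free measure. The indicator of $\{\sum_{v\in Q}x_v>0\}$ then has posterior variance at least $e^{-2b}/4$. An update can change it only when the sum is $\pm1$, so its Dirichlet form is at most $R^de^{-3b}$. The spectral gap is thus at most $4R^de^{-b}$. The mixing time is at least $\log2$ divided by the gap, which proves the theorem. \hfill$\square$

\end{document}
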